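\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Action}{\mathcal{A}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Small flux symplectic isotopies and a counterexample to the bounded isometry conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Symplectomorphisms act by conjugation as isometries of Hofer's metric. Lalonde and Polterovich conjectured in 1997 that, among those symplectically isotopic to the identity, only the Hamiltonian ones act with bounded displacement. We disprove this conjecture in every even dimension at least $14$. We also show, by an energy/depth estimate on cyclic covers, that it does hold for small flux, both on our examples and on all strongly semipositive K\"ahler manifolds.
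\end{abstract}

\section{Introduction and main statement}

The group $\Ham(M)$ of a closed connected symplectic manifold $(M,\omega)$ carries Hofer's norm
$$
\|f\|=\inf\Big\{\int_0^1\osc(H_t)\,dt\ \Big|\ \phi_H^1=f\Big\},\qquad \osc=\max-\min,
$$
which is invariant under conjugation by all symplectomorphisms. Lalonde and Polterovich \cite{LP} call a symplectomorphism $\phi$ \emph{bounded} if
$$
r(\phi)=\sup_{f\in\Ham(M)}\|\phi f\phi^{-1}f^{-1}\|
$$
is finite. Bounded maps form a group that contains $\Ham(M)$. Their \emph{bounded isometry conjecture} states that every bounded element of the identity component $\Symp_0(M)$ is Hamiltonian. They proved it for surfaces and for products of surfaces of positive genus. Later work treats products of surfaces with a manifold having $b_1=0$ \cite{LPe}, the Kodaira--Thurston manifold and linear tori \cite{HanKT,HanSp}, and manifolds whose first cohomology is carried by punctured tori \cite{CP}. To our knowledge the general case has remained open.

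Boundedness depends only on the flux of an isotopy from the identity to $\phi$, and our aim is to examine the conjecture according to the size of this flux. The starting point is an idea of Barraud and Gadbled \cite{BG}. They cut an integration cover of a degree one class into slices, and control the depth of the curves defining the PSS morphism by the energy needed to cross each slice. We use this estimate to show that a bounded map cannot displace the wall between two slices. For many manifolds, this rules out small non-zero fluxes.

The argument says nothing about a flow that carries each slice exactly onto the next one, and this is where the conjecture fails.

\begin{theorem}\label{thm:main}
For every $n\geq7$ there are a closed connected symplectic manifold $M$ of dimension $2n$ and a symplectic flow $(\phi^t)_{t\in\R}$ on $M$ such that:
\begin{enumerate}
\item $\phi^1$ is bounded and is not Hamiltonian;
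\item $\phi^t$ is unbounded for every $t\notin\Z$;
\item every symplectic isotopy of $M$ whose flux is non-zero and small enough ends at an unbounded map.
\end{enumerate}
In particular, the bounded isometry conjecture is false.
\end{theorem}

\begin{remark}
The proof gives non-Hamiltonian elements of $\Symp_0(M)$ for which $r$ is arbitrarily small. Since Hofer's norm dominates the spectral norm, the spectral version of the conjecture, proposed in \cite{HanSp}, is false too. We do not know what happens in dimensions $4$ to $12$.
\end{remark}

Recall that $M^{2n}$ is \emph{strongly semipositive} if no $A\in\pi_2(M)$ satisfies $\omega(A)>0$ and $2-n\leq c_1(A)<0$. This covers monotone manifolds, manifolds where $\omega$ or $c_1$ vanishes on $\pi_2$, and all $4$-manifolds. The last two statements of theorem \ref{thm:main} come from the following criterion.

\begin{theorem}\label{thm:criterion}
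Let $M$ be closed, connected and strongly semipositive, and let $\Sigma\subset M$ be a closed connected cooriented hypersurface that does not separate $M$. Then every symplectomorphism $\phi$ with $\phi(\Sigma)\cap\Sigma=\varnothing$ is unbounded.
\end{theorem}

\begin{remark}
The criterion of \cite{LP} requires $\phi$ to displace an incompressible Lagrangian submanifold of non-positive curvature, and the argument of \cite{HanKT,HanSp} for tori uses hypersurfaces without contractible closed characteristics. Here $\Sigma$ is subject to no dynamical condition.
\end{remark}

As a corollary, the conjecture holds near the identity on a large class of manifolds. So does Han's non-extension conjecture \cite{HanBi}.

\begin{proposition}\label{prop:kahler}
Let $M$ be a closed connected strongly semipositive K\"ahler manifold, for instance any K\"ahler surface. Every symplectic isotopy whose flux is non-zero and small enough ends at an unbounded map. Hence, if $b_1(M)>0$, Hofer's metric has no bi-invariant extension to $\Symp_0(M)$.
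\end{proposition}

\begin{remark}
Holomorphic curves are needed only for the statements of unboundedness. The first statement of theorem \ref{thm:main} is proved in section \ref{sec:twist} by a direct construction. There $\phi^1$ acts through a twist that is homotopically non-trivial, but can be squeezed at finite Hofer cost onto an isotropic sphere of subcritical dimension.
\end{remark}

\subsection{Moduli spaces and spectral invariants}

Until the end of section \ref{sec:small}, $M$ is closed, connected and strongly semipositive. We recall what we need from Hamiltonian Floer theory; see \cite{PSS,Oh,EP} and \cite[chapter 12]{MS}.

Let $\Lambda$ be the field of series $\sum q^{\lambda_i}$ over $\Z/2$, with real exponents tending to $-\infty$. Let $QH=H_*(M;\Z/2)\otimes\Lambda$, with quantum product $*$, unit $[M]$ and point class $\pt$. The largest exponent in $a\in QH\setminus\{0\}$ is denoted by $\val(a)$.

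We set $dH_t=-\omega(X_H,\cdot)$. The action of a $1$-periodic orbit $x$ with a capping disc $w$ is
$$
\Action_H(x,w)=\int_0^1H_t(x(t))\,dt-\int w^*\omega .
$$
For $H$ non-degenerate, the Floer complex $CF(H)$ is a finite dimensional $\Lambda$-vector space filtered by the action, on which $q^\lambda$ raises the action by $\lambda$. The PSS morphism identifies its homology with $QH$. In particular, $\pt$ is represented by the cycle that counts rigid finite energy solutions $u:\R\times S^1\to M$ of
\begin{equation}\label{eq:pss}
\partial_su+J\big(\partial_tu-\chi(s)X_H(u)\big)=0
\end{equation}
with $u(-\infty)$ equal to a given generic point. Here $\chi$ is non-decreasing, equal to $0$ for $s\leq-1$ and to $1$ for $s\geq0$. Such a solution extends to $\C=\{-\infty\}\cup(\R\times S^1)$ and caps its limit orbit at $+\infty$.

The spectral invariant $c(a,H)$ is the infimum of the actions of the cycles representing $a\neq0$. It extends by continuity to all $H$. Write $H\#K$ and $\bar H$ for the usual generators of $\phi_H^t\phi_K^t$ and $(\phi_H^t)^{-1}$. Then:
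\begin{itemize}
\item[(S1)] $c(a,0)=\val(a)$.
\item[(S2)] $\int_0^1\min(H_t-K_t)\,dt\leq c(a,H)-c(a,K)\leq\int_0^1\max(H_t-K_t)\,dt$.
\item[(S3)] $c(a*b,H\#K)\leq c(a,H)+c(b,K)$ whenever $a*b\neq0$.
\item[(S4)] If $\phi_L^1=\mathrm{id}$, there is an invertible $S\in QH$ such that $c(a,L\#H)=c(S*a,H)$ for all $a$ and $H$.
\end{itemize}
In (S4), $S$ is a Seidel element \cite{Seidel}, multiplied by the power of $q$ that absorbs the shift of action.

\section{Energy/depth estimates}\label{sec:depth}

Fix a hypersurface $\Sigma$ as in theorem \ref{thm:criterion}, and a compatible almost complex structure $J$ with its associated metric. Cutting $M$ along $\Sigma$ gives a connected slice. Gluing $4m$ copies of this slice cyclically gives a connected cover $\pi:M_{4m}\to M$, which is again strongly semipositive. Its walls $\Sigma_j$, $j\in\Z/4m$, are the lifts of $\Sigma$.

In this section $V:M_{4m}\to[0,T]$ is an autonomous Hamiltonian supported in the open region made of the $2m$ slices from $\Sigma_0$ to $\Sigma_{2m}$. The wall $\Sigma_{3m}$ then lies $m$ slices deep in the region where $V$ vanishes. We show that the point class does not feel $V$ when this depth is large compared with $T$.

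\subsection{Average estimate}

Let $u$ solve \eqref{eq:pss} for a non-degenerate $H$, with limit orbit $x$. An integration by parts in $s$ gives
\begin{equation}\label{eq:average}
E(u)=\iint|\partial_su|^2\,ds\,dt=\iint\chi'(s)H_t(u)\,ds\,dt-\Action_H(x,u).
\end{equation}
The measure $\chi'(s)\,ds\,dt$ has mass one. So if the action is positive, the energy is less than $\max H$, and the transition annulus $[-1,0]\times S^1$ meets the region $\{H>0\}$.

\subsection{Energy of curves with a deep center}

Choose $R>0$ smaller than the injectivity radius of $M$, and such that distinct walls are more than $4R$ apart in all the covers. By the monotonicity lemma \cite{Gromov}, after shrinking $R$ there is $\hbar>0$ with the following property. If a non-constant compact connected $J$-holomorphic curve passes through a point $z$ and has no boundary in $B(z,R)$, then its area in this ball is at least $\hbar$. These balls project isometrically to $M$, so $R$ and $\hbar$ are independent of $m$.

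The next lemma adapts the estimate of \cite[section 2]{BG}. As there, we first find a circle on which the depth varies little, and then count the slices crossed by the disc it bounds.

\begin{lemma}\label{lem:depth}
Consider a finite energy solution $u:\C\to M_{4m}$ of \eqref{eq:pss} for $H=V$, with finitely many trees of $J$-holomorphic spheres attached. If this configuration meets both $\Sigma_{3m}$ and $\supp V$, its total energy is at least $(m-1)\hbar$.
\end{lemma}

\begin{proof}
As the energy is finite, there are arbitrarily large $s_0$ such that $\int_0^1|\partial_su(s_0,t)|\,dt<R$. Take $s_0$ so large that all the trees are attached in the disc $\{s<s_0\}$, and that the union $Y$ of the trees and of $u(\{s\leq s_0\})$ meets both $\Sigma_{3m}$ and $\supp V$. Outside $\supp V$ the map $u$ is $J$-holomorphic, so $|\partial_tu|=|\partial_su|$. Hence the part of the loop $\gamma=u(s_0,\cdot)$ lying outside $\supp V$ has length less than $R$.

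Being connected, $Y$ meets all the walls $\Sigma_{2m+1},\dots,\Sigma_{3m}$, or all the walls $\Sigma_{3m},\dots,\Sigma_{4m-1}$. Pick points $z_1,\dots,z_m$ of $Y$, one on each of these walls. The balls $B(z_i,2R)$ are pairwise disjoint and miss $\supp V$. If $\gamma$ meets $B(z_i,R)$, it is too short to leave $B(z_i,2R)$. Therefore $\gamma$ misses at least $m-1$ of the balls $B(z_i,R)$.

Since $Y$ is connected and is not a point, each $z_i$ lies on a non-constant component. By unique continuation, this component is not locally constant at a preimage of $z_i$. So each of these $m-1$ balls contains energy at least $\hbar$.
\end{proof}

\subsection{Upper bound for the point class}

\begin{lemma}\label{lem:half}
If $(m-1)\hbar>T$, then $c(\pt,V)\leq0$ on $M_{4m}$.
\end{lemma}

\begin{proof}
Suppose that $c(\pt,V)>\delta>0$. Choose non-degenerate Hamiltonians $H_l\to V$ and regular almost complex structures $J_l\to J$, both converging in $C^\infty$, and generic points $p_l\to p\in\Sigma_{3m}$. For large $l$, the PSS cycle of $p_l$ has action greater than $\delta$. So there is a solution $u_l$ of \eqref{eq:pss} for $(H_l,J_l)$, with $u_l(-\infty)=p_l$, whose capped limit orbit has action greater than $\delta$.

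By \eqref{eq:average}, for large $l$ we have $E(u_l)\leq T$, and $V\circ u_l>\delta/2$ at some point of $[-1,0]\times S^1$. By Gromov compactness, a subsequence converges on compact subsets of $\C$ to a solution for $(V,J)$ with finitely many trees of spheres attached. This configuration has energy at most $T$, contains $p$ and meets $\supp V$. This contradicts lemma \ref{lem:depth}.
\end{proof}

\section{Unbounded symplectomorphisms for small flux}\label{sec:small}

\subsection{From the two halves of the cover to the manifold}

To combine the two halves of $M_{4m}$ we need a max inequality. Inequalities of this kind are proved under various hypotheses in \cite{HLS,GT,Tanny,BT}. The version below follows from the Mayer--Vietoris argument of Varolgunes \cite{Var}, which we carry out in our setting.

\begin{lemma}\label{lem:max}
If $V_1,V_2\geq0$ are autonomous and have disjoint supports, then for all $a\neq0$,
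$$
c(a,V_1+V_2)\leq\max\big(c(a,V_1),c(a,V_2)\big).
$$
\end{lemma}

\begin{proof}
Fix $\lambda$ greater than the right hand side, and $\delta>0$. Let $U_1,U_2$ be open neighborhoods of the supports, with smooth boundaries and disjoint closures. Let $f_0$ be a $C^2$-small Morse function with $\osc f_0<\delta$. Its only $1$-periodic orbits are its critical points, and we may assume that its flow needs time greater than $1$ to travel between $U_1$ and $U_2$. Approximate $V_i$ by a time dependent function $V_i'$ that is positive on $U_i$ and zero elsewhere, and put
$$
H_{ij}=f_0+iV_1'+jV_2',\qquad i,j\in\{0,1\}.
$$
No $1$-periodic orbit of $H_{ij}$ meets both $U_1$ and $U_2$. Multiplying the $V_i'$ by generic functions close to $1$, we make the four Hamiltonians non-degenerate, and ensure that $dV_i'$ is not identically zero in $t$ at any critical point of $f_0$ in $U_i$. We take the approximations so close that $c(a,H_{10})<\lambda$, $c(a,H_{01})<\lambda$ and $|H_{11}-V_1-V_2|<\delta$.

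Decreasing $i$ or $j$ from $1$ to $0$ defines four continuation maps, all denoted by $\kappa$. The monotone paths across the square $[0,1]^2$ define a homotopy $h$ between the two compositions. The $s$-independent solutions for a map that changes $i$ are exactly the orbits that miss $U_1$. Indeed, one that met $U_1$ would be a critical point of $f_0$ along which $dV_1'=0$. These solutions are regular, since $V_1'$ vanishes to infinite order along them. The same applies to $j$ and $U_2$, and to $h$ and $U_1\cup U_2$. All other solutions are regular for generic domain dependent almost complex structures.

On $\mathcal C=CF(H_{11})\oplus CF(H_{10})\oplus CF(H_{01})\oplus CF(H_{00})$ consider the differential
$$
D(y,y_1,y_2,y_0)=(\partial y,\ \partial y_1+\kappa y,\ \partial y_2+\kappa y,\ \partial y_0+\kappa y_1+\kappa y_2+hy).
$$
Along any solution counted by $D$, the action drops by $E(u)-\iint\partial_sH\geq0$. In a basis of orbits rescaled to have action $0$, we thus have $D=D_0+D_-$. Here the entries of $D_-$ have only negative exponents, while $D_0$ has entries in $\Z/2$, squares to zero and counts $s$-independent solutions.

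The complex defined by $D_0$ splits into summands indexed by the underlying loops $x$. If $x$ misses $U_1$, the maps that change $i$ are isomorphisms on its summand. Otherwise $x$ misses $U_2$, and the maps that change $j$ are. Each summand is therefore acyclic, and there is a matrix $\Theta$ over $\Z/2$ with $D_0\Theta+\Theta D_0=1$. Then $D\Theta+\Theta D=1+N$, where $N$ commutes with $D$ and lowers the action by a definite amount. Every cycle $z$ is the boundary of $\Theta(1+N)^{-1}z$, whose action is at most that of $z$.

Now let $z_1\in CF(H_{10})$ and $z_2\in CF(H_{01})$ represent $a$, with actions less than $\lambda$. Then $\kappa z_1+\kappa z_2$ is a boundary in $CF(f_0)$. The boundary depth of this complex is at most $\osc f_0$ \cite{UsherDepth}, so there is a primitive $w$ of action less than $\lambda+\delta$. The cycle $(0,z_1,z_2,w)$ then equals $D(y,y_1,y_2,y_0)$ for a chain of action less than $\lambda+\delta$. Thus $\partial y=0$ and $\kappa y$ is homologous to $z_1$, so $y$ represents $a$. We conclude that $c(a,V_1+V_2)\leq\lambda+2\delta$.
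\end{proof}

\begin{proposition}\label{prop:wall}
Let $\Sigma$ be as in theorem \ref{thm:criterion}. If an autonomous Hamiltonian $G$ satisfies $G\leq b$ near $\Sigma$, then $c(\pt,G)\leq b$.
\end{proposition}

\begin{proof}
By (S2) we may suppose that $b=0$, and replace $G$ by a larger function $V:M\to[0,T]$ that vanishes near $\Sigma$. Choose $m$ with $(m-1)\hbar>T$. Cutting $M_{4m}$ along $\Sigma_0$ and $\Sigma_{2m}$ writes $V\circ\pi=V_1+V_2$ with disjoint supports. Lemma \ref{lem:half} applies to $V_1$, and also to $V_2$ after relabeling the walls. By lemma \ref{lem:max}, $c(\pt,V\circ\pi)\leq0$.

It remains to see that $c(\pt,H)\leq c(\pt,H\circ\pi)$ for all $H$. By continuity we may take $H$ non-degenerate. Lift regular Floer data from $M$ to $M_{4m}$. A Floer cylinder between contractible orbits has a unique lift once its input is lifted, and a solution of \eqref{eq:pss} has a unique lift once its center is lifted. Projection of capped orbits is therefore a chain map $CF(H\circ\pi)\to CF(H)$ that sends the PSS cycle of a point to the PSS cycle of its image. It does not increase the action, which proves the inequality.
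\end{proof}

\subsection{Proof of theorem \ref{thm:criterion}}

Spectral invariants depend on Hamiltonian paths and not only on their ends (see \cite{McDuff} for a study of this issue). The following lemma bounds the effect of loops on the point class.

\begin{lemma}\label{lem:loops}
There is a constant $C$, depending only on $(M,\omega)$, such that for all $H$,
$$
\|\phi_H^1\|\geq-c(\pt,H)-c(\pt,\bar H)-C.
$$
\end{lemma}

\begin{proof}
Let $I=QH*\pt$. Choose a $\Lambda$-linear map $\sigma:QH\to QH$ with $\sigma(y)*\pt=y$ for $y\in I$. If $C$ is the largest exponent in the matrix of $\sigma$ in a basis of $H_*(M;\Z/2)$, then $\val(\sigma(y))\leq\val(y)+C$. By (S1) and (S3),
$$
c(y,H)\leq\val(y)+C+c(\pt,H)\qquad\text{for all } y\in I\setminus\{0\}.
$$
Let $K$ satisfy $\phi_K^1=\phi_H^1$. Apply (S4) to $L=K\#\bar H$, and put $y=S*\pt$. As $L\#H=K$, we obtain
\begin{gather*}
\int_0^1\min K_t\,dt\leq c(\pt,K)=c(y,H)\leq\val(y)+C+c(\pt,H),\\
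\val(y)=c(\pt,L)\leq c([M],K)+c(\pt,\bar H)\leq\int_0^1\max K_t\,dt+c(\pt,\bar H).
\end{gather*}
Combine the two lines and take the infimum over $K$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:criterion}]
Choose a function $H$ equal to $1$ near $\Sigma$, whose support is displaced by $\phi$. The commutator of $\phi$ and $\phi_H^T$ is the time one map of
$$
G=T\,(H\circ\phi^{-1}-H).
$$
We have $G=-T$ near $\Sigma$, and $\bar G=-G=-T$ near $\phi(\Sigma)$. Proposition \ref{prop:wall} applies to both hypersurfaces, so lemma \ref{lem:loops} gives $\|\phi_G^1\|\geq2T-C$. Now let $T\to+\infty$.
\end{proof}

\subsection{Small flux}

\begin{lemma}\label{lem:small}
Suppose that a vector space $\mathcal X$ of symplectic vector fields is mapped isomorphically onto $H^1(M;\R)$ by $X\mapsto[\omega(X,\cdot)]$, and that every non-zero $X\in\mathcal X$ is transverse to some non-empty closed hypersurface. Then every symplectic isotopy whose flux is non-zero and small enough ends at an unbounded map.
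\end{lemma}

\begin{proof}
A connected closed hypersurface transverse to $X$ is cooriented. It does not separate, because the flow of $X$ preserves the volume. Transversality is an open condition on $X$, and the unit sphere of $\mathcal X$ is compact. So there is $t_0>0$ such that, for $|X|=1$ and $0<t\leq t_0$, the time $t$ map of $X$ displaces such a hypersurface. This map is unbounded by theorem \ref{thm:criterion}. The end of any other isotopy with the same flux differs from it by a Hamiltonian diffeomorphism, and is unbounded as well.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:kahler}]
Let $\mathcal X$ consist of the metric duals of the harmonic $1$-forms. If $X$ is dual to $\alpha$, then $\omega(X,\cdot)=-\alpha\circ J$ is harmonic too. So $\mathcal X$ is made of symplectic fields and is isomorphic to $H^1(M;\R)$.

Let $\alpha\neq0$, and let $Z_\alpha$ be its zero set. Locally $\alpha$ is the real part of the differential of a holomorphic function, and such a function is locally constant on its critical set. The local primitives of $\alpha$ that vanish on $Z_\alpha$ therefore glue near $Z_\alpha$. So $\alpha$ is exact on a compact neighborhood $U$ of $Z_\alpha$ with smooth boundary.

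The kernel of $H^1(M;\R)\to H^1(U;\R)$ is a rational subspace. It contains $[\alpha]$ and is spanned by closed forms that vanish on $U$. Adding a small combination of these to $\alpha$, we get a closed form $\beta$ in a non-zero rational class, with $\beta=\alpha$ on $U$. Since $\alpha(X)=|\alpha|^2$, we can also arrange that $\beta(X)>0$ outside $Z_\alpha$. A multiple of $\beta$ is the differential of a surjective map $M\to\R/\Z$. A regular level of this map avoids $Z_\alpha$, so it is transverse to $X$, and lemma \ref{lem:small} applies.

Finally, a bi-invariant extension $d$ of Hofer's metric would give $r(\phi)\leq2d(\mathrm{id},\phi)<\infty$ for all $\phi\in\Symp_0(M)$.
\end{proof}

\section{From Dehn twists to bounded symplectomorphisms}\label{sec:twist}

Our manifold will be a mapping torus times a torus, and $(\phi^t)$ will be the suspension flow. The Kodaira--Thurston manifold has this form, but there the return map is unbounded \cite{HanKT}. We need a monodromy that is homotopically non-trivial and yet has very thin support.

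We obtain it by symplectic reduction of the Dehn twist of $T^*S^7$. Twists related through Hopf fibrations also appear in \cite{Torricelli}. Our model was suggested by the result of Biran and Jerby \cite{BJ} that the complement of a hyperplane section of the Grassmannian $\Gr(2,5)$ is subcritical.

\subsection{A twist along an isotropic sphere}

The group $G=SU(2)$ of unit quaternions acts freely and isometrically on $S^7\subset\HH^2$ by left multiplication. The quotient map is the Hopf fibration $\nu:S^7\to S^4$. Identify $T^*S^7$ with $TS^7$, and write a vector at $x$ as $p=p_h+\xi x$, with $p_h$ horizontal and $\xi\in\mathrm{Im}\,\HH$. The moment map of the lifted action is $(x,p)\mapsto\xi$.

The group $G$ also acts on $\C^2$, with a quadratic moment map $\mu:\C^2\to\mathrm{Im}\,\HH$. We have $|\mu(v)|=|v|^2/2$, and $2\mu$ restricts to a Hopf map $\eta:S^3\to S^2$. Consider the $12$-dimensional symplectic quotient
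$$
P=\{(x,p,v)\in T^*S^7\times\C^2\mid \xi=-\mu(v)\}/G .
$$
The map $\mathrm{pr}[x,p,v]=\nu(x)$ makes $P$ a vector bundle over $S^4$, with fiber coordinates $(p_h,v)\in\R^4\times\C^2$. Its zero section $Z$ is isotropic. Since $\mu$ is quadratic, the symplectic normal bundle of $Z$ is $E=S^7\times_G\C^2$, whose second Chern number is $\pm1$. The function
$$
\rho=|p|=\big(|p_h|^2+|v|^4/4\big)^{1/2}
$$
is proper on $P$, and its sublevel sets are disc bundles shrinking to $Z$.

The Hamiltonian flow of $|p|$ on the complement of the zero section of $T^*S^7$ is
$$
\sigma_\theta(x,p)=\Big(x\cos\theta+\frac p{|p|}\sin\theta,\ \ p\cos\theta-|p|\,x\sin\theta\Big).
$$
It is $G$-equivariant and preserves $\xi$. Fix a smooth non-increasing function $\zeta:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $\epsilon>0$ let
$$
g_\epsilon[x,p,v]=\big[\sigma_{\pi\zeta(|p|/\epsilon)}(x,p),\,v\big].
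$$
For small $|p|$ this equals $[-x,-p,v]=[x,p,-v]$. So $g_\epsilon$ extends to a symplectomorphism of $P$ that is supported in $\{\rho\leq\epsilon\}$, preserves $\rho$, and fixes $Z$ pointwise.

\begin{lemma}\label{lem:squeeze}
The maps $g_\epsilon$ commute with each other. For $\epsilon'<\epsilon$, the map $g_\epsilon g_{\epsilon'}^{-1}$ is the time one map of a smooth function $k(\rho)$, supported in $\{\rho\leq\epsilon\}$, whose oscillation is at most $\pi\epsilon$.
\end{lemma}

\begin{proof}
The first claim holds because $\sigma_\theta$ preserves $|p|$. For the second, take $k'(\rho)=\pi\zeta(\rho/\epsilon)-\pi\zeta(\rho/\epsilon')$, with $k=0$ on $[\epsilon,\infty)$. Then $0\leq k'\leq\pi$, and $k$ is constant near $0$, so $k(\rho)$ is smooth.
\end{proof}

Let $\Delta\cong D^8$ be a fiber of the disc bundle $\{\rho\leq\epsilon\}$. The map $\mathrm{pr}\circ g_\epsilon$ is constant on $\partial\Delta$, and so defines a class in $\pi_8(S^4)$.

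\begin{lemma}\label{lem:variation}
This class has order exactly $2$.
\end{lemma}

\begin{proof}
Suppose that $\Delta$ lies over $\nu(x)$. On one point compactifications, our map is the composition
$$
(\R^4\times\C^2)^+\longrightarrow(T_xS^7)^+\longrightarrow S^7\xrightarrow{\ \nu\ }S^4 .
$$
The first arrow is $(p_h,v)\mapsto p_h-\mu(v)x$. It is homotopic to the fivefold suspension of $\eta$, which generates $\pi_8(S^7)=\Z/2$. The second arrow is $p\mapsto x\cos\theta+\frac p{|p|}\sin\theta$, where $\theta=\pi\zeta(|p|/\epsilon)$ decreases from $\pi$ to $0$. It has degree $\pm1$. Finally, $\nu_*:\pi_8(S^7)\to\pi_8(S^4)$ is injective, because the fiber $S^3$ is null-homotopic in $S^7$.
\end{proof}

\subsection{Detecting the twist in a closed manifold}

\begin{lemma}\label{lem:B}
For every $d\geq11$ there is a smooth complete intersection $B\subset\Gr(2,5)$ of degrees $(1,d)$ containing:
\begin{itemize}
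\item an embedded $4$-sphere $S'$ with trivial normal bundle;
\item a class $S\in\pi_4(B)$ with $S\cdot S'=1$ and $c_2(TB)(S)=\pm1$.
\end{itemize}
The manifold $B$ has real dimension $8$ and is simply connected. Moreover $\pi_2(B)=\Z$, and $c_1(TB)$ equals $4-d$ on the generator of positive area.
\end{lemma}

\begin{proof}
Let $W$ be the compact Milnor fiber of $q(z)=z_0^2+z_1^2+z_2^2+z_3^3+z_4^{11}$. It is a parallelizable $3$-connected $8$-manifold, whose intersection form is unimodular, of rank $20$ and signature $\pm16$ \cite{Brieskorn}. As this form is indefinite, there are $e,e'\in H_4(W)=\pi_4(W)$ with $e\cdot e=0$ and $e\cdot e'=1$. By the Whitney trick, $e$ is represented by an embedded sphere $S'$. Its normal bundle is stably trivial and has Euler number $0$, so it is trivial.

Let $Y$ be a smooth hyperplane section of $\Gr(2,5)$ in the Pl\"ucker embedding. Choose linear forms $\ell,\ell_0,\dots,\ell_4$ such that the $z_i=\ell_i/\ell$ are local coordinates centered at a point of $Y$. For small $\delta\neq0$, the section $\ell^d(q(z)-\delta)$ of $\mathcal O_Y(d)$ cuts out a copy of $W$ transversally near this point. By Bertini's theorem, a generic nearby section has a smooth zero set $B$, which still contains a diffeomorphic copy of $W$.

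By the Lefschetz hyperplane theorem, $\pi_i(B)\to\pi_i(\Gr(2,5))$ is bijective for $i\leq3$ and onto for $i=4$. With the adjunction formula, this gives the last assertions.

Viewing quaternionic lines as complex planes defines a map $S^4=\HH P^1\to\Gr(2,4)\subset\Gr(2,5)$. The tautological bundle $\tau$ pulls back to a bundle with Chern character $2+x$, where $x$ generates $H^4(S^4;\Z)$. So the tangent bundle $\tau^*\otimes(\C^5/\tau)$ pulls back to a bundle with Chern character $(2+x)(3-x)=6+x$. Lift this sphere to a class $S_0\in\pi_4(B)$. The normal bundle of $B$ is a sum of line bundles, hence is trivial over $S^4$, and so $c_2(TB)(S_0)=\pm1$.

Since $W$ is parallelizable, $2c_2(TB)(e')=-p_1(TB)(e')=0$. The class $S=S_0+(1-S_0\cdot e)\,e'$ therefore has the required properties.
\end{proof}

Equip $B$ with the Fubini--Study form and let $F=B\times\T^4$, where $\T^4=\R^4/\Z^4$ is standard. Let $O\subset\T^4$ be a small open ball centered at $0$. By general position, $S$ is represented by a smooth embedding $S^4\to B\times O$.

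Complex bundles of a given rank at least $2$ over $S^4$ are classified by $c_2$, and $TS^4\otimes\C$ is trivial. After composing with a reflection of $S^4$ if necessary, the pull back of $TF$ is thus isomorphic to $(TS^4\otimes\C)\oplus E$. This provides an isotropic monomorphism $TS^4\to TF$. It is homotopic through monomorphisms to the differential of the embedding, since the Stiefel manifold $V_4(\R^{12})$ is $7$-connected.

Gromov's h-principle for subcritical isotropic embeddings \cite[section 12.4]{EM} applies to an embedding of less than half the dimension, on which $\omega$ is exact, and whose differential is homotopic through monomorphisms to an isotropic one. It states that such an embedding is isotopic to an isotropic embedding. We obtain an isotropic sphere in $B\times O$ in the class $\pm S$. Its symplectic normal bundle has the same $c_2$ as $E$, and so is isomorphic to $E$.

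By Weinstein's isotropic neighborhood theorem, $\{\rho<2\epsilon_0\}\subset P$ embeds symplectically in $B\times O$ for some $\epsilon_0>0$, with $Z$ going to this sphere. We regard it as a subset of $F$. We extend the $g_\epsilon$, $\epsilon\leq\epsilon_0$, by the identity, and set $g=g_{\epsilon_0}$.

\begin{proposition}\label{prop:essential}
The symplectomorphism $g$ of $F$ is not homotopic to the identity.
\end{proposition}

\begin{proof}
Let $u:F\to B\to S^4$ be the projection followed by the Pontryagin--Thom map of a tubular neighborhood $S'\times D^4$. The restriction $u|_Z$ has degree $\pm S\cdot S'=\pm1$.

Let $S''$ be a parallel copy of $S'$ outside this neighborhood, and let $\iota$ be the inclusion of $N=S''\times\T^4$ in $F$. Then $u\circ\iota$ is constant, and $N\cdot Z=\pm1$. After a homotopy, $\iota$ is transverse to $Z$. After a further homotopy, for some small $\epsilon$, the set $\iota^{-1}\{\rho\leq\epsilon\}$ is a union of disjoint discs, each mapped diffeomorphically onto a fiber $\Delta$. The number of these discs is odd.

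The maps $u\circ g_\epsilon\circ\iota$ and $u\circ\iota$ agree outside the discs. The bundle $\{\rho\leq\epsilon\}$ retracts onto $Z$ by $\mathrm{pr}$. So on each disc, the difference class of the two maps is, up to sign, the image under $u|_Z$ of the class of lemma \ref{lem:variation}. As $u|_Z$ is a homotopy equivalence, this image $\beta\in\pi_8(S^4)$ has order $2$, and the sum over the discs is again $\beta$. Since $u\circ\iota$ is null-homotopic, $u\circ g_\epsilon\circ\iota$ is homotopic to the composition
$$
N\longrightarrow N/N'=S^8\xrightarrow{\ \beta\ }S^4 ,
$$
where $N'$ is the $7$-skeleton of $N$ for the product cell structure.

Consider the Puppe sequence $[\Sigma N',S^4]\to\pi_8(S^4)\to[N,S^4]$, in which $\Sigma$ denotes suspension. Free and based homotopy classes agree here, as $S^4$ is simply connected. The first arrow is induced by the suspension of the attaching map of the top cell. This suspension is null-homotopic, because $N$ is a product of spheres. So only $0\in\pi_8(S^4)$ is sent to the trivial class, and $u\circ g_\epsilon\circ\iota$ is essential.

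Hence $g_\epsilon$ is not homotopic to the identity. By lemma \ref{lem:squeeze}, neither is $g$.
\end{proof}

\subsection{Hofer estimate near a nowhere coisotropic submanifold}

Usher \cite{UsherSub} proved that a nowhere coisotropic submanifold can be moved to any of its Hamiltonian images with arbitrarily small energy. We need the corresponding statement for germs, which follows from his use of Poisson brackets.

\begin{lemma}\label{lem:germ}
Let $Q$ be a closed submanifold of a closed symplectic manifold $M$, none of whose tangent spaces is coisotropic. For all $f\in\Ham(M)$ and $\delta>0$, we can write $f=hf'$ in $\Ham(M)$, where $\|h\|<\delta$ and $f'$ is the identity near $Q$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the Hofer closure of the subgroup of $\Ham(M)$ made of the maps that are the identity near $Q$. It is a group, since the metric is bi-invariant. We must show that $\mathcal G=\Ham(M)$. Let
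$$
\mathfrak g=\{H\in C^\infty(M)\mid\phi_H^t\in\mathcal G\text{ for all }t\}.
$$
This set is stable under scaling, and is closed in $C^\infty(M)$ for the uniform norm. It therefore contains the ideal $I_Q$ of functions vanishing on $Q$, as these are uniform limits of functions vanishing near $Q$.

Let $H,K\in\mathfrak g$. The path $\phi_H^s\phi_K^s$ is generated by $H+K\circ\phi_H^{-s}$, so the Hofer distance from $\phi_H^s\phi_K^s$ to $\phi_{H+K}^s$ is $O(s^2)$. By bi-invariance, $(\phi_H^{t/l}\phi_K^{t/l})^l$ converges to $\phi_{H+K}^t$ as $l\to\infty$. Thus $\mathfrak g$ is a vector space. It contains $H\circ\phi_K^s$, whose flow is conjugate in $\mathcal G$ to that of $H$. Taking the uniform limit of $(H\circ\phi_K^s-H)/s$, we see that it contains $\{H,K\}$.

At each point of $Q$, the hypothesis provides $a,b\in I_Q$ with $\{a,b\}\neq0$. By a partition of unity, any function $H$ agrees on $Q$ with a finite sum $\sum c_i\{a_i,b_i\}$, where $a_i,b_i\in I_Q$ and $c_i\in C^\infty(M)$. Then $H-\sum\{c_ia_i,b_i\}\in I_Q$, and so $H\in\mathfrak g$.

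Hence $\mathcal G$ contains all autonomous Hamiltonian diffeomorphisms. Their products are Hofer dense, as one sees by approximating a Hamiltonian by one that is piecewise constant in time.
\end{proof}

\subsection{Proof of theorem \ref{thm:main}}

Fix $n\geq7$, and take $B$ from lemma \ref{lem:B} with $d\geq\max(11,n+3)$. Let
$$
\tilde M=\R\times(\R/\Z)\times F\times\T^{2n-14},
$$
with coordinates $(\theta_1,\theta_2,x,w)$ and the product symplectic form, equal to $d\theta_1\wedge d\theta_2$ on the first two factors. Let $M$ be the quotient of $\tilde M$ by the group generated by
$$
\Gamma(\theta_1,\theta_2,x,w)=(\theta_1+1,\theta_2,g^{-1}(x),w),
$$
and let $(\phi^t)$ be the flow of $\partial/\partial\theta_1$ on $M$. The $g_\epsilon$ commute with $g$, so letting them act on the variable $x$ defines symplectomorphisms $\psi_\epsilon$ of $M$, for $\epsilon\leq\epsilon_0$. By construction $\phi^1=\psi_{\epsilon_0}$.

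\paragraph{The map $\phi^1$ is bounded.}
Let $Q=\{x\in Z\}\subset M$. This closed submanifold is nowhere coisotropic, since $Z$ has dimension $4$ in the $12$-manifold $F$. The supports of the $\psi_\epsilon$ shrink to $Q$ as $\epsilon\to0$.

Fix $\epsilon\leq\epsilon_0$, $f\in\Ham(M)$ and $\delta>0$, and write $f=hf'$ as in lemma \ref{lem:germ}. For $\epsilon'<\epsilon$ small enough, $\psi_{\epsilon'}$ and $f'$ have disjoint supports. Writing $[a,b]=aba^{-1}b^{-1}$, we get
$$
\|[\psi_{\epsilon'},f]\|=\|[\psi_{\epsilon'},h]\|\leq2\delta .
$$
The function $k(\rho)$ of lemma \ref{lem:squeeze} is invariant under $g$, so it descends to $M$. Therefore $\psi_\epsilon\psi_{\epsilon'}^{-1}$ is Hamiltonian, with norm at most $\pi\epsilon$ whatever the value of $\epsilon'$. It follows that $\|[\psi_\epsilon,f]\|\leq2\pi\epsilon+2\delta$. As $f$ and $\delta$ were arbitrary,
$$
r(\psi_\epsilon)\leq2\pi\epsilon .
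$$
In particular $r(\phi^1)\leq2\pi\epsilon_0$.

\paragraph{The map $\phi^1$ is not Hamiltonian.}
Suppose that $\phi^1=\phi_H^1$, and lift $(\phi_H^t)$ to an isotopy $(\tilde f_t)$ of $\tilde M$ starting at the identity. Then $\tilde f_1$ is a lift of $\psi_{\epsilon_0}$, so for some $l\in\Z$,
$$
\tilde f_1(\theta_1,\theta_2,x,w)=\Gamma^l(\theta_1,\theta_2,g(x),w).
$$
Thus $\tilde f_1$ raises the height $\theta_1$ of every point by $l$. Averaging over $M$, we find
$$
l\int_M\omega^n=\int_0^1\!\!\int_M d\theta_1(X_{H_t})\,\omega^n\,dt=\pm n\int_0^1\!\!\int_M d\theta_1\wedge dH_t\wedge\omega^{n-1}\,dt=0 .
$$
So $l=0$. Restricting $\tilde f_t$ to a copy of $F$ and projecting back to $F$ then gives a homotopy from the identity to $g$. This contradicts proposition \ref{prop:essential}, and the first statement is proved. The $\psi_\epsilon$ differ from $\phi^1$ by Hamiltonian diffeomorphisms, so they all lie in $\Symp_0(M)\setminus\Ham(M)$.

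\paragraph{Non-integer times.}
We have $\pi_2(M)=\pi_2(B)$, and a spherical class of positive area has $c_1\leq4-d\leq1-n$. So $M$ is strongly semipositive. For $t\notin\Z$, the map $\phi^t$ displaces the non-separating hypersurface $\{\theta_1=0\}$, and is unbounded by theorem \ref{thm:criterion}.

\paragraph{Small flux.}
Let $z_1,\dots,z_{2n-8}$ be the coordinates $\theta_1,\theta_2$ together with those of $\T^4$ and $\T^{2n-14}$. If $z_j$ is not a coordinate of $\T^4$, let $X_j=\partial/\partial z_j$. If it is, then $\partial/\partial z_j$ has a Hamiltonian on a ball of $\T^4$ slightly larger than $O$. We cut this Hamiltonian off and subtract its field from $\partial/\partial z_j$. The result is a symplectic field $X_j$ that vanishes over $O$ and equals $\partial/\partial z_j$ outside the larger ball.

As $g$ is supported in $B\times O$, all the fields $X_j$ and all the hypersurfaces $\{z_j=1/2\}$ are well defined in $M$. A field $\sum a_jX_j$ is transverse to $\{z_j=1/2\}$ whenever $a_j\neq0$. It then has non-zero volume flux through this hypersurface, so it is not Hamiltonian. The Wang sequence gives $b_1(M)\leq2n-8$, so the span of the $X_j$ maps isomorphically onto $H^1(M;\R)$. Lemma \ref{lem:small} now gives the third statement, and completes the proof of theorem \ref{thm:main}.\qed

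\end{document}
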